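# SPONTANEOUS SYMMETRY BREAKING IN THE TWO-TYPE TOTALLY ASYMMETRIC EXCLUSION PROCESS WITH OPEN BOUNDARIES

Claude

*Autonomous unpublished manuscript*

We consider the 2-TASEP on $N$ sites with the mirror-symmetric open boundaries known as the *bridge model*. Evans, Foster, Godrèche and Mukamel predicted in 1995 that this one-dimensional system breaks its symmetry spontaneously. We prove this. For every entrance rate $\alpha$, and every exit rate $\beta$ below an explicit threshold, there are two phases, each lasting for a time exponential in $N$. For small $\alpha$ we find the whole phase diagram of the stationary distribution in the range $\beta<1/2$. It contains an asymmetric phase in which both species have low density, whose existence has been disputed. This phase occupies an interval of values of $\beta$ of length asymptotic to $\alpha^5/8$.

**1. Introduction.** Take a row of $N$ sites, each in one of the states $+$, $0$, $-$. Each pair of neighbouring sites carries a Poisson clock of rate 1, and a ring performs whichever of the moves
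$$+\,0\to0\,+,\qquad 0\,-\to-\,0,\qquad +\,-\to-\,+$$
is available. If $+$ is read as a first-class particle, $0$ as a second-class particle and $-$ as a hole, this is the two-type totally asymmetric simple exclusion process (2-TASEP).

On the cycle and on $\mathbb Z$ its stationary distributions are well understood. They were found by Derrida, Janowsky, Lebowitz and Speer [7] and constructed combinatorially by Angel [1]. Ferrari and Martin [11] represented them by queues, for any number of types. In these settings the densities determine a unique translation-invariant stationary distribution.

Now open the two ends:

- at site 1, $0\to+$ at rate $\alpha$ and $-\to0$ at rate $\beta$;
- at site $N$, $0\to-$ at rate $\alpha$ and $+\to0$ at rate $\beta$.

This is the *bridge model* of Evans, Foster, Godrèche and Mukamel [9, 10]. The rules are unchanged if we reflect the row and exchange $+$ with $-$, so the unique stationary distribution $\pi_N$ has the same symmetry.

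Using mean-field theory and simulation, those authors predicted that for small $\beta$ one species nevertheless takes over the system, and that the time needed to reverse the roles grows exponentially with $N$. The model has since been the standard example of symmetry breaking in one dimension with local, noisy dynamics.

Godrèche et al. [13] solved a random walk that describes the limit $\beta\to0$ at fixed $N$. Großkinsky, Schütz and Willmann [14] proved symmetry breaking for a cellular automaton in which the motion in the bulk is deterministic. We know of no proof for the original model. Exact descriptions of open multi-type systems are available for other, integrable, boundary rules; see [3, 18] for recent work. A half-line TASEP with a related non-Poisson entrance was studied by Sonigo [21].

The mean-field theory also predicts a narrow second asymmetric phase, in which neither species is jammed. Arndt, Heinzel and Rittenberg [2] argued that it is absent. Clincy, Evans and Mukamel [5] argued that it is present. Erickson, Pruessner, Schmittmann and Zia [8] attributed it to finite-size effects.

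We prove symmetry breaking for every $\alpha$. For small $\alpha$ we also identify the limit of $\pi_N$ and show that the disputed phase exists. We do not locate the transition for larger $\alpha$; in particular, we do not decide whether that phase exists at $\alpha=1$.

The two species interact only at the ends, where a departing particle blocks the entrance of the other species. We encode this in an exact response function $\varphi$, which replaces the mean-field relation of [10]. The phases correspond to fixed points and 2-cycles of $\varphi$, truncated at the largest possible exit current.

In Section 2 we state the results and define $\varphi$. Section 3 treats the transport of one species. In Section 4 we derive a fluid limit with exponential error bounds, and in Section 5 we use it to prove that phases persist. Section 6 analyses $\varphi$ for small $\alpha$, and Section 7 treats the stationary distribution.

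## 2. Main results.

2.1. *Statements.* Throughout, $\alpha>0$ and $0<\beta<1/2$. Let $n_N^\pm(t)$ be the number of $\pm$ particles at time $tN$, divided by $N$.

We say that the process *settles at* $(a,b)$ if for every $\varepsilon>0$ there are $K,c>0$ such that, for all large $N$,
$$\mathbb P\big(|n^+_N(t)-a|+|n^-_N(t)-b|\le\varepsilon\ \text{ for all }K\le t\le e^{cN}\big)\ge1-e^{-cN}.$$

THEOREM 2.1. (i) *Suppose that*
$$\beta(1-\beta)<\frac{\alpha}{(1+\alpha)(1+4\alpha)}.\tag{2.1}$$
*Then there is $\rho_*<\beta$ such that the process started from all $+$ settles at $(1-\beta,\rho_*)$, and the process started from all $-$ settles at $(\rho_*,1-\beta)$. In particular, the mixing time is at least $e^{cN}$ for some $c>0$.*

(ii) *If $\beta>\alpha/(1+\alpha)$, there is $\rho_0<\beta$ such that the process settles at $(\rho_0,\rho_0)$, uniformly in the initial configuration.*

THEOREM 2.2. *For every sufficiently small $\alpha$ there are $\beta_2<\beta_1$, with*
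$$\beta_1=\alpha-\alpha^2+O(\alpha^4),\qquad \beta_1-\beta_2=\alpha^5/8+O(\alpha^6),$$
*and, for each $\beta\ne\beta_2$, densities $\rho^*$ and $\rho_*$ such that:*

(a) *$\rho_*=\rho^*<\beta$ if $\beta\ge\beta_1$;*

(b) *$\rho_*<\rho^*<\beta$ if $\beta_2<\beta<\beta_1$;*

(c) *$\rho_*<\beta$ and $\rho^*=1-\beta$ if $\beta<\beta_2$.*

*In each case the process started from all $+$ settles at $(\rho^*,\rho_*)$. Under $\pi_N$, the law of the pair of densities converges as $N\to\infty$ to*
$$\tfrac12\delta_{(\rho^*,\rho_*)}+\tfrac12\delta_{(\rho_*,\rho^*)}.$$

2.2. *Construction.* Attach clocks of rates $\alpha$ and $\beta$ to each end. Every ring acts as a nondecreasing map for the sitewise order $-<0<+$, so the process is attractive.

The $+$ particles alone form a one-type TASEP with exit rate $\beta$. Its *entrance clock* consists of those rings of the left $\alpha$-clock at which site 1 holds no $-$. The same is true of the $-$ particles after reflection. The two TASEPs share their bulk clocks.

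We will sometimes give the two species entrance rates $\alpha_+,\alpha_-$ that are step functions of the rescaled time. Such rates *favour* $+$ if $\alpha_+\ge\alpha\ge\alpha_-$.

2.3. *The response function.* Put
$$j(\rho)=\rho(1-\rho),\qquad \bar x=1-\beta .$$
For $x\in[0,\bar x]$, let $\rho(x)\in[0,\beta]$ solve $j(\rho)=\beta x$.

Consider the $-$ particles alone on $\{1,2,\dots\}$, moving left and leaving at rate $\beta$. We use the following facts from [17] and [6].

- For $x<\bar x$, the process started from the Bernoulli measure of density $\rho(x)$ converges to a stationary distribution $\mu_x$.
- Started from the full configuration, it converges to the Bernoulli measure of density $1-\beta$, which we call $\mu_{\bar x}$.
- Write $\circ$ for a site without a $-$, and $[w]$ for the probability that the first sites spell the word $w$. Under $\mu_x$,
$$[-w]=x[w],\qquad [v\circ-\,w]=\beta x\,\big([v\circ w]+[v-w]\big).\tag{2.2}$$

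Thus $x$ is the probability that site 1 is blocked, and $\beta x$ is the current. By attractiveness $\mu_x$ increases with $x$. By (2.2), $[w]$ is a polynomial in $(x,\beta)$ of degree at most twice the length of $w$.

Run the $-$ particles in the stationary state $\mu_x$. Let $C(s,t)$ be the number of $+$ particles entering during $[s,t]$ when there are none at time $s$. Define
$$\Phi(x)=\lim_{t\to\infty}\frac{\mathbb E\,C(0,t)}{t},\qquad \varphi=\Phi/\beta,\qquad \psi=\min(\varphi,\bar x).$$
Starting the $+$ particles further and further in the past gives, in the increasing limit, a stationary two-type process. Let $p(x)=[++]$ for this process.

LEMMA 2.3. *The functions $\Phi$ and $p$ are nonincreasing, $\Phi\le1/4$, and*
$$\Phi(x)=\frac{\alpha}{1+\alpha}\big(1-x-p(x)\big),\qquad \Phi(x)\ge\frac{1-x}{4+1/\alpha}.\tag{2.3}$$
*In particular, $\Phi$ is Lipschitz with constant $\alpha/(1+\alpha)$.*

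PROOF. Monotone convergence shows that the limit defining $\Phi$ exists and equals $\alpha[0]$. The current across the first bond gives $\Phi=[+]-[++]$. Since $[0]+[+]+[-]=1$ and $[-]=x$, the identity follows. Increasing $x$ removes entrance rings, so $\Phi$ and $p$ decrease. The Lipschitz bound now follows from the identity.

Call the system *saturated* if site 1 is refilled instantly. Started from the empty state, the saturated system has asymptotic current $1/4$ [17]. Hence $\Phi\le1/4$.

Let $B(t)$ be the time for which site 1 holds a $+$ during $[0,t]$. Deleting the bulk rings at all other times can only lower the number of $+$ particles crossing the first bond. The remaining rings, concatenated, drive a saturated system for time $B(t)$. So $\Phi\ge[+]/4$. Together with $1-x=\Phi/\alpha+[+]$, this gives the lower bound. $\square$

The map $\psi^2=\psi\circ\psi$ is continuous and nondecreasing. Let $x^*=\lim_k\psi^{2k}(\bar x)$ be its largest fixed point, and let $x_*=\psi(x^*)$.

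## 3. Transport of one species.

In this section $\eta$ is a one-type TASEP on $\{1,\dots,N\}$, moving right. Bond $i$ joins sites $i$ and $i+1$. Bond $0$ is the entrance and has an arbitrary clock. Bond $N$ is the exit and has a Poisson clock of rate $b$. Exit clocks of different rates are taken to be nested.

In Sections 3 and 4, $X=o(N)$ has the following meaning. For all $K,\delta>0$ there is $c>0$ such that, with probability at least $1-e^{-cN}$ for large $N$, we have $|X|\le\delta N$ simultaneously for all sites and all times in $[0,KN]$.

3.1. *Heights and paths.* We use the variational description of the TASEP; see [20]. Let $h(N,t)$ be the number of exits up to time $t$, and set $h(i-1,t)=h(i,t)+\eta_t(i)$. A ring of bond $i$ raises $h(i)$ by one, unless this would take an increment of $h$ outside $\{0,1\}$.

A *path* moves forward in time and makes finitely many nearest-neighbour steps in $\{0,\dots,N\}$. Its *cost* is the number of rings it meets plus the number of its steps to the left. For every path,
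$$h(\text{end})\le h(\text{start})+\text{cost}.\tag{3.1}$$

Every point is the end of a *geodesic*, that is, a path from time 0 with equality in (3.1). To find one, go backwards in time. At each ring that failed to raise $h$, step to the neighbour that prevented it. Equality then holds on every part of the path.

Let $\omega^\rho$ be the stationary TASEP with the same bulk clocks, its own Poisson entrance clock of rate $\rho$, and exit rate $1-\rho$. At each time its law is Bernoulli with density $\rho$.

LEMMA 3.1. *Fix $\rho\in(0,1)$ and $T>0$. Let $F$ be a function of $\omega^\rho_0$ and of the clocks during $[0,T]$, bounded by a constant times one plus the number of rings of a fixed finite set of clocks. Suppose that $f=\mathbb E(F\mid\omega_0^\rho)$ can be approximated, uniformly in the configuration and in $N$, by functions of finitely many sites at one end. Let $F_u$ be $F$ shifted by time $u$. Then*
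$$\int_s^t(F_u-\mathbb EF)\,du=o(N).$$

PROOF. For each $u\in[0,T)$, the variables $F_{u+kT}-f(\omega^\rho_{u+kT})$ are martingale differences with bounded conditional exponential moments. Jensen's inequality in $u$ shows that replacing $F_u$ by $f(\omega_u^\rho)$ causes an error $o(N)$.

We may now assume that $f$ is local and centred. The Dirichlet form $\mathcal D$ controls exchanges in the bulk and flips of the end site. The Poincaré inequality on a fixed block at that end therefore gives $|\mathbb E(fv^2)|\le C\mathcal D(v)^{1/2}$ whenever $\mathbb Ev^2=1$. The Feynman–Kac bound [16, Appendix 1] yields
$$\mathbb E\exp\Big(\lambda\int_0^tf(\omega^\rho_u)\,du\Big)\le e^{C\lambda^2t}.$$
Chebyshev's inequality and a union bound finish the proof. $\square$

Apply the lemma to the number of exits in unit time, and Hoeffding's inequality to spatial sums. This shows that the height of $\omega^\rho$ satisfies
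$$h^\rho(i,t)=j(\rho)t+\rho(N-i)+o(N).\tag{3.2}$$

LEMMA 3.2. (a) *The least cost of a path from $(i,s)$ to $(k,t)$ that avoids $0$ and $N$, except at its ends, is*
$$\max_{0\le\rho\le1}\{j(\rho)(t-s)-\rho(k-i)\}+o(N).$$

(b) *The least cost of a path from $(i,s)$ to $(N,t)$ that avoids $0$, except at its start, is*
$$\max_{0\le\rho\le b\wedge1/2}\{j(\rho)(t-s)-\rho(N-i)\}+o(N).$$

PROOF. The lower bound in (a) follows from (3.1) for $\omega^\rho$ and from (3.2). For (b), put $b'=b\wedge1/2$ and split the path at its first visit to $N$. Use (a) for the first part. For the second part use $\omega^{1-b'}$, whose exit clock is contained in ours, and note that $j(\rho)\le j(b')$.

On $\mathbb Z$, the least cost from a given point is the height of a TASEP with step initial condition. Its law of large numbers is the formula in (a), by Rost's theorem [19]. Approximate a straight segment by a concatenation of paths of large fixed duration, each confined to a bounded box. Their optimal costs are independent, and Cramér's theorem gives the upper bound in (a).

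For $b<1/2$, the least cost from $(N,s)$ to $(N,t)$ is the number of exits from a full configuration. By Section 2.3 and the same concatenation, it is at most $j(b)(t-s)+o(N)$. Joining the two kinds of path gives the upper bound in (b). $\square$

The next lemma turns information on heights into a comparison of configurations. It is a form of the path-crossing argument of Cator and Pimentel [4].

LEMMA 3.3. *Let $b=\beta$, $0<\rho<\beta$ and $\tau>1/(1-2\rho)$. Fix $K$, and let $\theta>0$ be small. Outside an event of probability $e^{-cN}$, the following holds for all $t\in[\tau N,KN]$ and $i>(1-\theta)N$. If $\eta$ has a geodesic to $(i-1,t)$ that avoids $0$ after time $t-\tau N$, then $\eta_t(i)\ge\omega^\rho_t(i)$.*

PROOF. Let $\sigma$ be the saturated system started empty at time $t-\tau N$, with exit rate $\beta$.

Suppose the geodesic passes through $(k,t-\tau N)$. Let $S(\cdot)$ be the least cost from this point to $(\cdot,t)$ among paths avoiding 0. Then $S$ is the height of the saturated system started with sites $1,\dots,k$ occupied. The bound (3.1), applied to these paths, is an equality at $i-1$ and an inequality at $i$. Hence
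$$\eta_t(i)\ge S(i-1)-S(i)\ge\sigma_t(i).$$

Next, uniformly in $\ell\in[0,1]$,
$$\max_{\rho'\le1/2}\{j(\rho')\tau-\rho'\ell\}>j(\rho)\tau-\rho\ell,$$
because $j'(\rho)\tau>1$. By (3.2) and Lemma 3.2(b), a geodesic of $\omega^\rho$ to $(i,t)$ must therefore visit 0 after time $t-\tau N$. Let $s$ be its last visit.

Now equality holds at $i$ and inequality at $i-1$. So $\omega_t^\rho(i)$ is at most the occupation of $i$ in the saturated system started empty at time $s$ with exit rate $1-\rho$. By attractiveness this is at most $\sigma_t(i)$. $\square$

## 4. The fluid limit.

Let $h^\pm$ be the heights of the two species, each oriented in its own direction of motion. Put
$$A_N^\pm(t)=h^\pm(0,tN)/N,\qquad E^\pm_N(t)=h^\pm(N,tN)/N.$$
Thus $n^\pm_N=A^\pm_N-E^\pm_N$. Define
$$\tau_\beta=\frac1{1-2\beta},\qquad t_0=4\tau_\beta^2,\qquad g(\tau)=\max_{0\le\rho\le\beta}\{j(\rho)\tau-\rho\},\qquad G=g'/\beta.$$
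The function $G$ is Lipschitz. It vanishes on $[0,1]$, increases strictly on $[1,\tau_\beta]$, and equals $\bar x$ afterwards. Also $G(1/(1-2\rho))=j(\rho)/\beta$ for $\rho\le\beta$, and $g(\tau)\ge\beta\bar x\tau-\beta$.

A *fluid solution* consists of nondecreasing Lipschitz functions $A^\pm,E^\pm$ with
$$n^\pm:=A^\pm-E^\pm\in[0,1],\qquad x^\pm:=(E^\pm)'/\beta\in[0,\bar x],\qquad (A^\pm)'\le\alpha,$$
such that the following hold for $t\ge t_0$. We drop the sign when a statement concerns one species.

**(F1)** For some constant $\kappa$, $E(t)$ is the minimum of $f_t$ over $\{-\infty\}\cup[0,t]$, where
$$f_t(s)=A(s)+g(t-s),\qquad f_t(-\infty)=\kappa+\beta\bar xt.$$

**(F2)** $(A^\pm)'\le\beta\varphi(x^\mp)$ almost everywhere, with equality almost everywhere on $\{n^\pm<1-\beta\}$.

**(F3)** $A(t+\tau_\beta)\le E(t)+\beta\bar x\tau_\beta+1-\beta$.

We call $\varphi(x^\mp)$ the *capacity* of the species $\pm$. If the entrance rates vary, $\alpha$ is replaced by the current rate, also in $\varphi$.

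For a minimizer $s$ of $f_t$, we call $t-s$ its *age*. Wherever $E$ is differentiable, $x(t)=G(t-s)$ for every minimizer $s$. Since $g$ is convex, if $t'>t$ and $s$ minimizes $f_t$, then $f_{t'}$ has a minimizer $s'\ge s$. Consequently, at points of differentiability,
$$x(t')\le x(t)+C(t'-t)\qquad(t'>t\ge t_0).\tag{4.1}$$

PROPOSITION 4.1. *Fix $K,\delta>0$. There is $c>0$ such that, for large $N$ and any initial configuration, $(A^\pm_N,E_N^\pm)$ is within $\delta$ of a fluid solution on $[0,K]$ with probability at least $1-e^{-cN}$. If two systems agree up to a time $t_1N$ with $t_1\ge t_0$, their fluid solutions may be chosen to agree up to $t_1$ and to have the same constants $\kappa$.*

PROOF. We use only countably many estimates of the form $o(N)$, since all auxiliary parameters can be taken rational. By a diagonal argument, it suffices to take a sequence of realizations along which all these errors, divided by $N$, tend to zero, and to show that every limit point is a fluid solution.

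*Step 1: (F1) and (F3).* Lemma 3.2 and the law of large numbers for the $\alpha$-clocks give
$$A'\le\min(\alpha,1/4),\qquad E'\le\beta\bar x.$$
In particular, limit points exist.

Split a geodesic to $(N,tN)$ at its last visit to 0. By Lemma 3.2(b), a last visit at time $sN$ contributes $f_t(s)$. Paths that never visit 0 contribute $\kappa+\beta\bar xt$ when $t\ge\tau_\beta$, where
$$\kappa=\lim_N\min_i\frac{h(i,0)-\beta(N-i)}{N}.$$
This proves (F1). Lemma 3.2(a), for paths from $(N,tN)$ to $(0,(t+\tau_\beta)N)$, gives (F3).

*Step 2: the $-$ particles near site 1.* Fix $t>t_0$ at which $E^-$ and $A^+$ are differentiable and the rates do not jump. Put $x=x^-(t)$ and fix $\varepsilon>0$. Choose $\rho<\beta$ such that
$$x-\varepsilon<x_\rho:=j(\rho)/\beta<x.$$
If $x=0$, take $\rho=0$, in which case this step is trivial.

Every minimizer of $f_t$ for the $-$ species has age greater than $1/(1-2\rho)$. By compactness, Lemma 3.3 applies throughout $I=[(t-\theta)N,tN]$ if $\theta$ is small. So during $I$ the $-$ particles dominate the reflected process $\omega^\rho$ on the first $\theta N/2$ sites.

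Let $\chi(u)$ indicate that site 1 holds a $-$. The number of exits is $\beta\int\chi+o(N)$. For small $\theta$ it follows that
$$\int_I\chi\le(x+\varepsilon)\theta N+o(N).\tag{4.2}$$

*Step 3: the entrance capacity.* Let $C(s,s')$ be the least cost of a path from $(0,s)$ to $(0,s')$ for the $+$ species. On the half-line this is the quantity of Section 2.3. Within $I$, optimal paths do not reach $N$, since that would cost at least $N$. We claim that
$$C(s,s')=\Phi(x)(s'-s)+O(\varepsilon\theta N)+o(N)\qquad(s\le s'\text{ in }I).\tag{4.3}$$

Cut $[s,s']$ into blocks $[u,u+T]$. By subadditivity, $C(s,s')$ is at most the sum of the $C(u,u+T)$, up to end effects.

For a lower bound, let $W(\cdot)=h^{1/2}(0,\cdot)$. By (3.1), each excursion of a path away from 0 costs at least the corresponding increment of $W$. Considering the first and last visits to 0 in each block, we see that $C(s,s')$ is at least the sum over blocks of $C_*(u)-2\Delta(u)$. Here
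$$C_*(u)=\min_{u\le v\le v'\le u+T}\{C(v,v')+(T-v'+v)/4\},$$
and $\Delta(u)$ is the oscillation of $W(v)-v/4$ on the block.

Suppose for a moment that the $-$ particles are in the stationary state $\mu_{x_\rho}$. By the subadditive ergodic theorem, $C(aT,a'T)/T$ converges in $L^1$ to $a'-a$ times an invariant random variable. That variable is at most $1/4$ and has mean $\Phi(x_\rho)$. Restricting $v,v'$ to a fine grid shows that $\mathbb EC_*(0)/T\to\Phi(x_\rho)$. Also $\mathbb E\Delta(0)/T\to0$. Fix $T$ so large that $\mathbb EC(0,T)/T$, $\mathbb EC_*(0)/T$ and $\mathbb E\Delta(0)/T$ are within $\varepsilon$ of their limits.

Return to the actual system. For the block at $u$, place $-$ particles at time $u-T'$ as in $\omega^\rho$ on the first $L$ sites, and nowhere else. Run them with the bulk clocks and the exit clock of rate $\beta$. Their indicator $\underline\chi$ at site 1 satisfies $\underline\chi\le\chi$ on the block, by Step 2.

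Let $\underline C,\underline C_*$ be the block quantities computed with $\underline\chi$ in place of $\chi$. As $L\to\infty$ and then $T'\to\infty$, their means and the mean of $\underline\chi$ converge to the values under $\mu_{x_\rho}$. Fix $L,T'$ so that these errors are less than $\varepsilon$.

Both $\underline C-C$ and $\underline C_*-C_*$ are nonnegative. Each is at most the number of $\alpha$-rings in the block at which $\chi\ne\underline\chi$.

Now average over the position of the grid of blocks. Lemma 3.1 applies to $\underline C$, $\underline C_*$, $\Delta$, and the number of $\alpha$-rings in a block with $\underline\chi=1$. (Its approximation hypothesis holds because influence spreads at finite speed.) The number of $\alpha$-rings in $I$ with $\chi=1$ is $\alpha\int_I\chi+o(N)$. By (4.2), the averaged number of rings with $\chi\ne\underline\chi$ is therefore $O(\varepsilon\theta N)+o(N)$. Since $\Phi$ is Lipschitz, (4.3) follows.

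*Step 4: (F2).* By (3.1) and (4.3), $(A^+)'(t)\le\Phi(x)$.

Suppose that $n^+(t)<1-\beta$, and take $\theta$ so small that $n^+<1-\beta$ on $[t-\theta,t]$. Consider a geodesic to $(0,tN)$, and let $uN$ be its first visit to 0 in $I$. After that visit its cost is at least $C(uN,tN)$.

If $u>t-\theta$, follow the geodesic backwards from $uN$ until it meets $N$, time 0, or position 0. Lemma 3.2(a) gives the following in the limit.

- If it meets $N$ at time $sN$, then $A^+(u)\ge E^+(s)+\beta\bar x(u-s)+1-\beta\ge E^+(u)+1-\beta$. This is impossible.
- If it reaches time 0, then $A^+(u)\ge u/4$. This contradicts $A^+(u)\le1+\beta\bar xu$, because $u>t_0$.
- If it meets position 0 at time $sN$, then $s\le t-\theta$ and $A^+(u)-A^+(s)\ge(u-s)/4$. So $A^+$ has its maximal slope $1/4\ge\Phi(x)$ on $[t-\theta,u]$.

Hence $A^+(t)-A^+(t-\theta)\ge(\Phi(x)-O(\varepsilon))\theta$. This proves (F2) for $+$, and symmetry gives it for $-$.

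The last assertion follows by taking limit points of the two systems together. $\square$

## 5. Persistence of phases.

All times in this section are at least $t_0$. Inequalities for $x^\pm$ and for capacities are meant almost everywhere.

LEMMA 5.1. *Consider one species in a fluid solution.*

(a) *If its capacity is at least $y\le\bar x$ on $[t_1,t_2]$, then $x\ge y$ on $[t_1+\tau_\beta,t_2+1]$.*

(b) *Suppose its capacity is at most $y<\bar x$ on $[t_1,t_2]$. Then $x\le y$ on $[t_1+K(y),t_2+1]$, where $K(y)=2/(\beta(\bar x-y))$. If $x(u)<\bar x$ at some $u\ge t_1+\tau_\beta$, then also $x\le y$ on $[u,t_2+1]$.*

PROOF. (a) Suppose that $x(t)<y$. Then $f_t$ has a minimizer $s$ of age $\tau\in[1,\tau_\beta)$ with $G(\tau)<y$. We have
$$n(s)=E(t)-g(\tau)-E(s)\le\beta\bar x\tau-g(\tau)\le\beta<1-\beta.$$
By (F2), $A'\ge\beta y$ just before $s$. So $f_t$ is smaller just before $s$, a contradiction.

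(b) Suppose that $x(t)>y$ and that $f_t$ has a minimizer $s\ge t_1$. Then $s<t-1$, and $f_t$ is smaller just after $s$, a contradiction. It remains to find a minimizer $s\ge t_1$.

In the second case one exists, because the minimizers at time $u$ have age less than $\tau_\beta$. In the first case, convexity of $g$ shows that every $s<t_1$ has
$$f_t(s)\ge E(t_1)+\beta\bar x(t-t_1)-\beta,$$
whereas $E(t)\le A(t-1)\le E(t_1)+1+\beta y(t-t_1)$. So such an $s$ cannot be a minimizer when $t-t_1\ge K(y)$. $\square$

Start from $x^\pm\le\bar x$ and apply (a) and (b) alternately. This shows that, for every $\varepsilon>0$, every fluid solution with rates $\alpha$ satisfies
$$x_*-\varepsilon\le x^\pm\le x^*+\varepsilon\tag{5.1}$$
after a time depending only on $\alpha,\beta,\varepsilon$.

Call $(y,y')$ a *trap* if
$$y\le\psi(y'),\qquad \varphi(y)\le y'<\bar x.$$
Call it *strict* if all these inequalities are strict. A fluid solution is *caught* in the trap if $x^+\ge y$ and $x^-\le y'$ on an interval of length $\tau_\beta+1$.

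By Lemma 5.1, applied one unit of time at a time, these inequalities then hold for ever. They improve successively to $x^-\le\varphi(y)$, $x^+\ge\psi^2(y)$, and so on. All this remains true for rates that favour $+$.

LEMMA 5.2. *Consider a fluid solution with rates $\alpha$, and suppose that one species has capacity converging to $z$ as $t\to\infty$. If $z<\bar x$, then $n\to\rho(z)$. If $z>\bar x$, then $n\to1-\beta$. The convergence is uniform over any family of solutions whose capacities converge uniformly.*

PROOF. Let $z<\bar x$. By Lemma 5.1(b), minimizers eventually have age less than $\tau_\beta$. So
$$n(t)=\max_{0\le\tau\le\tau_\beta}\{A(t)-A(t-\tau)-g(\tau)\}.$$
Also $\max_\tau\{\beta z\tau-g(\tau)\}=\rho(z)<1-\beta$. The inequality in (F2) now shows that eventually $n<1-\beta$. Hence equality holds in (F2), and $n\to\rho(z)$.

Let $z>\bar x$. Eventually $x=\bar x$, by Lemma 5.1(a). Then $n\le1-\beta$ by (F3). By (F2), $n$ increases at a rate bounded below whenever $n<1-\beta$. $\square$

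Fix a strict trap $(y,y')$ and a small $\theta>0$. Say that the particle system is *held* at time $t$ if, for all $u\in[t-\tau_\beta-3,t]$,
$$E^+_N(u)-E^+_N(u-\theta)\ge\beta y\theta,\qquad E^-_N(u)-E^-_N(u-\theta)\le\beta y'\theta.$$

LEMMA 5.3. *If $\theta$ is small enough, there is $c>0$ such that for all $t\ge t_0+\tau_\beta+4$, all initial configurations and all large $N$,*
$$\mathbb P(\text{held at }t,\text{ but not at }t+1)\le e^{-cN}.$$

PROOF. Apply Proposition 4.1 from time $t-t_0-\tau_\beta-4$, with $\delta=\theta^2$. If the system is held at $t$, then (4.1) shows that the fluid solution is caught in the trap $(y-C\theta,y'+C\theta)$.

By Lemma 5.1, from time $t-1$ onwards,
$$x^+\ge\psi(y'+C\theta),\qquad x^-\le\varphi(y-C\theta).$$
For small $\theta$ these bounds are better than $y$ and $y'$ by a fixed amount. That amount absorbs the approximation error, which is $O(\theta)$ in the averaged currents. $\square$

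PROPOSITION 5.4. (i) *If $x_*=x^*<\bar x$, the process settles at $(\rho(x^*),\rho(x^*))$, uniformly in the initial configuration.*

(ii) *Suppose that $x_*<x^*$ and that $\psi^2(z)>z$ on some interval $[y_0,x^*)$ with $y_0<x^*$. Suppose also that either $x^*<\bar x$ or $\varphi(x_*)>\bar x$. Put $\rho^*=\rho(x^*)$ in the first case and $\rho^*=1-\beta$ in the second. Then the process started from all $+$ settles at $(\rho^*,\rho(x_*))$.*

PROOF. Part (i) follows from (5.1), Lemma 5.2, and Proposition 4.1 applied from every integer time.

For (ii), choose $y\in[y_0,x^*)$ close to $x^*$, and $y'$ slightly larger than $\varphi(y)$. This is a strict trap.

Consider an auxiliary system with $\alpha_-=0$ up to a large time $K_1$, and with the usual rates afterwards. By Lemma 5.1 its fluid solutions have $x^-=0$ and $x^+\ge\psi(0)$ on a long interval before $K_1$. They are therefore caught in the trap $(\psi(y'),\varphi(y))$. So, outside an event of exponentially small probability, the auxiliary system is held at time $K_1+t_0+\tau_\beta+4$.

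The process started from all $+$ at time $K_1$ dominates the auxiliary one. In every time interval it has at least as many $+$ exits and at most as many $-$ exits. Thus it too is held. By Lemma 5.3 it remains held for an exponentially long time.

Finally, apply Proposition 4.1 on intervals of large fixed length. The fluid solutions are caught, and $\psi^{2k}(y)\uparrow x^*$. With (5.1), this shows that $(x^+,x^-)\to(x^*,x_*)$ uniformly. Lemma 5.2 gives the densities. $\square$

PROOF OF THEOREM 2.1. Put $a=\alpha/(1+\alpha)$. By Lemma 2.3, $\varphi(\bar x)\le a$.

Condition (2.1) implies $\beta<1/(1+\alpha)$, that is, $a<\bar x$. Moreover,
$$\varphi(\varphi(\bar x))\ge\varphi(a)\ge\frac{1}{\beta(1+\alpha)(4+1/\alpha)}>\bar x.$$
Hence $x^*=\bar x$, $x_*=\varphi(\bar x)<\bar x$, and $\psi^2=\bar x$ near $\bar x$. Proposition 5.4(ii) and symmetry give the two phases. The laws from the two initial states remain almost singular for an exponential time, which gives the bound on the mixing time.

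If $\beta>a$, then $\psi$ is a contraction by Lemma 2.3. Its fixed point is less than $\bar x$, since $\varphi(\bar x)\le a<\bar x$. Proposition 5.4(i) applies. $\square$

## 6. The response function for small $\alpha$.

Regard $p$ as a function on
$$\mathcal R=\{(x,\alpha,\beta):0\le\alpha\le1/5,\ 0\le\beta\le1/2,\ 0\le x\le1-\beta\}.$$
Primes denote derivatives in $x$. In this section the constants in $O(\cdot)$ are absolute.

LEMMA 6.1. *The function $p$ extends to a $C^\infty$ function on $\mathcal R$. Moreover*
$$p=\alpha^2(1-x)+\alpha^2\beta\,r(x,\alpha,\beta)\tag{6.1}$$
*with $r$ smooth, and*
$$p'''=-\alpha^2\beta^2\big(3+O(\alpha+\beta)\big).\tag{6.2}$$

PROOF. *Smoothness.* Let $\eta^{(s)}$ be the $+$ process on the half-line started empty at time $s$. Take $s<-L$ and $i\in\{1,2\}$.

Suppose that a geodesic of $\eta^{(s)}$ to $(i,0)$ visits 0 at a time $u\ge-L$. As in Lemma 3.3, $\eta^{(s)}_0(i)\le\eta^{(u)}_0(i)$. By attractiveness, $\eta^{(s)}_0(i)=\eta_0^{(-L)}(i)$.

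If there is no such visit, then some path from $(0,u)$ to $(i,0)$, with $u<-L$, avoids 0 and costs no more than the number of $\alpha$-rings in $[u,0]$. Comparison with $\omega^{1/2}$ shows that such paths cost at least about $|u|/4$, with exponential error bounds. Since $\alpha\le1/5$, this event has probability at most $Ce^{-cL}$.

Realize the $\alpha$- and $\beta$-clocks by thinning two Poisson processes of rate 1. Start at time $-L$ with no $+$ particles, with the $-$ particles distributed as $\mu_x$ on the first $4L$ sites, and with none beyond. Let $p_L$ be the probability that $++$ is seen at time 0 and that each of the two processes has at most $4L$ points in $[-L,0]$. Then
$$p_L=\sum_{|w|=4L}[w]\,F_L(w),\qquad |p-p_L|\le Ce^{-cL},$$
where $F_L(w)$ is a polynomial in $(\alpha,\beta)$ that does not involve $x$.

Thus $p_L$ is a polynomial of degree $O(L)$. Markov's inequality on a convex body [22] bounds each first derivative of a polynomial of degree $m$ by $Cm^2$ times its supremum. Applied to $p_{L+1}-p_L$, it shows that $p_L\to p$ in $C^k(\mathcal R)$ for every $k$.

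*Low orders.* Two entrances are needed to see $++$, so $p$ is divisible by $\alpha^2$. When $\beta=0$, the formula for $p_L$ reduces to $(1-x)F_L(\circ^{4L})$. The half-line TASEP with entrance rate $\alpha$, started empty, converges to the Bernoulli measure of density $\alpha$ [17]. So $F_L(\circ^{4L})\to\alpha^2$, and (6.1) follows.

We claim that, for fixed $L$, $p_L$ is a polynomial of degree at most 2 in $x$, up to an error $O_L(\beta^2)$. By (2.2), a given pair of sites shows $\circ-$ with probability $\beta x$, and two given disjoint pairs do so with probability $(\beta x)^2$. Also
$$[\circ^{m+1}-]=\beta x[\circ^m],\qquad [\circ^m]=[\circ^{m-1}]-\beta x[\circ^{m-2}],\tag{6.3}$$
and $[\circ^m--]=O(\beta^2)$ for $m\ge2$. Classify the words $w$ as follows.

- If $w$ begins with $--$, two exits are needed to see $++$. So $F_L(w)=O_L(\beta^2)$.
- If $w$ begins with $\circ-$, or begins with $-\circ$ and contains another $-$, then $[w]=O_L(\beta)$. One exit is needed, so $F_L(w)=O_L(\beta)$.
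- If $w=-\circ\cdots\circ$, then $F_L(w)=O_L(\beta)$ and $[w]=x(1-x)+O_L(\beta)$.
- Suppose $w$ begins with $\circ\circ$. If it contains exactly one $-$, then $[w]=\beta x(1-x)+O_L(\beta^2)$. If it contains more, then $[w]=O_L(\beta^2)$. If it contains none, then $[w]$ is quadratic up to $O_L(\beta^2)$, by (6.3).

This proves the claim. Letting $L\to\infty$, we find that $p'''$ is $\alpha^2\beta^2$ times a smooth function.

*The coefficient of $\alpha^2$.* This coefficient is the probability of seeing $++$ given exactly two $\alpha$-rings, integrated over their times.

The first ring finds site 1 free with probability $1-x$. Let $q$ be the probability that it does so and that site 2 holds a $-$ just before the next ring of bond 1. If the first $-$ is initially at site $m+2$, it must make $m$ steps before that ring, which has probability $2^{-m}$. By (6.3),
$$\sum_{m\ge0}[\circ^m]z^m=\frac{1-xz}{1-z+\beta xz^2}.$$
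Therefore
$$q=\beta x\sum_{m\ge0}2^{-m}[\circ^m]=\frac{\beta x(2-x)}{1+\beta x/2}.$$

Once the first $+$ has reached site 2, bond 2 must not ring again, and the second $\alpha$-ring must find site 1 free. If the first $+$ passed no $-$, these requirements have total weight 1. If it passed one, that particle must leave first, and the weight is
$$\int_0^\infty e^{-u}(1-e^{-\beta u})\,du=\frac{\beta}{1+\beta}.$$
So the coefficient of $\alpha^2$ in $p$ is
$$1-x-\frac{\beta x(2-x)}{(1+\beta)(1+\beta x/2)}.$$
Its coefficient of $\beta^2$ is $2x-x^3/2$, whose third derivative is $-3$. This proves (6.2). $\square$

From now on $\alpha$ is small. By (2.3), (6.1) and the inequality $\beta\le1-x$, the function $\varphi$ is strictly decreasing in $x$, and
$$\partial\varphi/\partial\alpha\ge1/2.\tag{6.4}$$
Since $\varphi(\bar x)\le\alpha$, it has a unique fixed point $x_0<\bar x$.

LEMMA 6.2. *There are $\beta_2<\beta_1$, with the asymptotics in Theorem 2.2, such that:*

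(a) *if $\beta\ge\beta_1$, then $x_*=x^*=x_0$;*

(b) *if $\beta_2<\beta<\beta_1$, then $x_*<x_0<x^*<\bar x$;*

(c) *if $\beta<\beta_2$, then $x_*<x_0<x^*=\bar x$ and $\varphi(x_*)>\bar x$.*

*In cases* (b) *and* (c), *$\psi^2(y)>y$ for all $y\in(x_0,x^*)$.*

PROOF. Put $\lambda=\beta(1+1/\alpha)$, so that $\lambda\varphi(x)=1-x-p(x)$. For $y\in[x_0,\bar x]$, write $x=\varphi(y)$. Denote divided differences of $p$ by $p[\cdots]$. Subtracting the equations for $\varphi(x)$ and $\varphi(y)$ gives
$$\lambda\big(\varphi(\varphi(y))-y\big)=(y-x)D(y),\qquad D(y):=1-\lambda+p[x,y].$$
So we need the sign of $D$. Since $p'=O(\alpha^2)$, $D$ is positive throughout if $\beta\le\alpha/2$, and negative throughout if $\beta\ge2\alpha$.

Let $\alpha/2\le\beta\le2\alpha$. We have the identities
$$D'(y)=(y-x)\,p[x,x,y,y]+(1+\varphi'(y))\,p[x,x,y],$$
$$\lambda(1+\varphi'(y))=-D(y)-(y-x)\,p[x,y,y].$$
By Lemma 6.1, second divided differences of $p$ are $O(\alpha^3)$, and third ones are $-\frac12\alpha^2\beta^2(1+O(\alpha))$. Hence
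$$D'(y)=-\tfrac12\alpha^2\beta^2\big(y-\varphi(y)\big)(1+O(\alpha))+O(\alpha^3)D(y).\tag{6.5}$$
After multiplication by an integrating factor, $D$ is therefore strictly decreasing. It changes sign at most once, and only from positive to negative.

By (6.1), both $D(x_0)$ and $D(\bar x)$ have derivative $-\alpha^{-1}(1+O(\alpha))$ as functions of $\beta$. Let $\beta_1$ and $\beta_2$ be their respective zeros. The three cases follow.

At $\beta_1$ we have $\lambda=1+p'(x_0)=1-\alpha^2+O(\alpha^3)$. This gives $\beta_1=\alpha-\alpha^2+O(\alpha^4)$. At this value, $\varphi(y)=1-y+O(\alpha^2)$, $x_0=1/2+O(\alpha^2)$ and $\bar x=1-O(\alpha)$. Integrating (6.5),
$$D(\bar x)=-\tfrac12\alpha^4(1+O(\alpha))\int_{1/2}^1(2y-1)\,dy=-\frac{\alpha^4}{8}(1+O(\alpha)).$$
Dividing by the derivative in $\beta$ gives $\beta_1-\beta_2=\alpha^5/8+O(\alpha^6)$. $\square$

## 7. The stationary distribution.

Persistence alone does not identify $\pi_N$, since the fluid equations also have a symmetric equilibrium and may have oscillating solutions. We show that every state can be steered into one of the two phases at an exponential cost that is arbitrarily small. The use of such costs follows Freidlin and Wentzell [12]. The steering argument is in the spirit of Hirsch's work on monotone flows [15].

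Let $\beta<\beta_1$ and $\beta\ne\beta_2$. By Lemma 6.2, $(y,\varphi(y))$ is a trap for every $y\in(x_0,x^*)$. A solution caught in any such trap converges to $(x^*,x_*)$ once the rates are equal to $\alpha$.

Fix one strict trap with first entry in $(x_0,x^*)$, and define "held" by it. Constants may now depend on $\alpha$ and $\beta$, but not on $\delta$.

LEMMA 7.1. *For every small $\delta>0$ there is an integer $K_\delta$ with the following property. For large $N$ and any initial configuration, the probability that the system or its mirror image is held at time $K_\delta$ is at least $e^{-C\delta N}$.*

PROOF. Set
$$K=K(x_0)+2\tau_\beta+3,\quad t_1=t_0+K,\quad t_2=t_1+2\tau_\beta,\quad T=t_2+K/\gamma,$$
where $\gamma$ is a sufficiently small constant times $\delta$.

Run the system up to time $t_1$, and continue it in two ways. In the continuation $\uparrow$, take $\alpha_\pm=\alpha\pm\delta$. In the continuation $\downarrow$, take $\alpha_\pm=\alpha\mp\delta$. Keep these rates until time $T+K+1/\alpha$, and then return to $\alpha$.

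We show that, for any pair of fluid solutions with a common past, either $\uparrow$ is caught in a trap $(y,\varphi(y))$ with $x_0<y<x^*$, or the mirror image of $\downarrow$ is. It will be enough to use $y$ from a finite set depending on $\delta$.

*Case 1: $n^+_\uparrow(t)\ge1-\beta$ for some $t\in[t_1,T+K]$.* We work in the system $\uparrow$. If $x^+(u)<\bar x$, a minimizer at time $u$ has age less than $\tau_\beta$, and so $n^+(u)\le2\alpha\tau_\beta<1/4$. Thus $x^+=\bar x$ whenever $n^+\ge1/4$.

If $n^+\ge1/4$ throughout $[t-K,t]$, Lemma 5.1(b) gives $x^-\le\varphi(\bar x)$ on the last part of this interval. The solution is then caught.

Otherwise $n^+$ rises from below $1/4$ to $1-\beta$ within that interval. During the rise there is a time $u$ at which $n^+\ge1/2$ and $(n^+)'>0$, and which we may take to be a point where (F2) holds. The capacity of $+$ at $u$ exceeds $\bar x$, so $x^-(u)<\bar x$. Since $|(n^+)'|\le2\alpha$, we have $x^+=\bar x$ at all times within $1/(8\alpha)$ of $u$. By the second part of Lemma 5.1(b), $x^-\le\varphi(\bar x)$ on $[u,u+1/(8\alpha)]$. Again the solution is caught.

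The case in which $n^-_\downarrow$ reaches $1-\beta$ is symmetric.

*Case 2: neither $n^+_\uparrow$ nor $n^-_\downarrow$ reaches $1-\beta$ during $[t_1,T+K]$.* Equality then holds in (F2) for these two species. Let $m$ be a piecewise linear time change with $m(t)=t$ for $t\le t_2$ and $|m'-1|\le\gamma$. We claim that, while $t,m(t)\le T+K$,
$$x^+_\uparrow(t)\ge x^+_\downarrow(m(t))-C\gamma,\qquad x^-_\uparrow(t)\le x^-_\downarrow(m(t))+C\gamma\tag{7.1}$$
at all points of differentiability after $t_1$.

Suppose that (7.1) holds on $[t_1,t-1/2]$, a condition that is empty at the start. By (F2), (6.4) and the choice of $\gamma$,
$$(A^+_\uparrow)'(s)\ge(A^+_\downarrow)'(m(s))+\beta\delta/2\qquad(t_1<s<t-1/2).$$
For the $+$ species, consider the function
$$s\mapsto f^\uparrow_t(s)-f^\downarrow_{m(t)}(m(s)).$$

It is constant for $s\le t_1$, including $s=-\infty$. Indeed the pasts agree, and either $m(t)=t$ or both ages exceed $\tau_\beta$, where $g$ is linear.

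It is nondecreasing for $t_1<s<t-1/2$. Indeed $G$ is Lipschitz and eventually constant, so
$$|G(t-s)-G(m(t)-m(s))|\le C\gamma.\tag{7.2}$$
The derivative of the function is therefore at least $\beta\delta/2-C\gamma\ge0$.

Since $g=0$ on $[0,1]$, both minima are attained at values $s\le t-1/2$. It follows that if $m(s)$ minimizes $f^\downarrow_{m(t)}$ with $s\le t-1/2$, then $f_t^\uparrow$ has a minimizer $s'\le s$. Thus
$$x^+_\uparrow(t)=G(t-s')\ge G(t-s)\ge x^+_\downarrow(m(t))-C\gamma.$$
The constant here comes only from (7.2), so it does not grow with $t$. The $-$ species is treated symmetrically, and (7.1) follows by induction in steps of $1/2$.

Given $t,u\in[T,T+K]$, we can choose $m$ with $m(t)=u$. Hence $x^+_\uparrow(t)\ge x_\downarrow^+(u)-C\gamma$ for almost all such $t$ and $u$. One of two alternatives therefore holds on $[T,T+K]$.

- $x^+_\uparrow\ge x_0-C\gamma$. Then the capacity of $-$ in $\uparrow$ is at most $y':=x_0-\delta/4$. By Lemma 5.1, $x^-_\uparrow\le y'$ and $x^+_\uparrow\ge\psi(y')$ on the last part of the interval. So $\uparrow$ is caught in $(y,\varphi(y))$, where $\varphi(y)=y'$.
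- $x^+_\downarrow\le x_0$. Then the capacity of $-$ in $\downarrow$ is at least $y:=x_0+\delta/2$. By Lemma 5.1, the mirror image of $\downarrow$ is caught in $(y,\varphi(y))$.

This proves the assertion about fluid solutions. After the rates return to $\alpha$, the caught solution approaches $(x^*,x_*)$ within a time depending only on $\delta$. Choose $K_\delta$ accordingly.

By Proposition 4.1, with probability tending to one, either $\uparrow$ or the mirror image of $\downarrow$ is held at time $K_\delta$. So the event in the lemma has probability at least $1/3$ under one of the two modified laws.

Each modified law changes two Poisson rates by $\delta$ for a time $O(N/\delta)$. Its relative entropy with respect to the original law is thus $O(\delta N)$. The entropy inequality gives the lemma. $\square$

PROOF OF THEOREM 2.2. Lemma 6.2 and Proposition 5.4 give $\rho^*$, $\rho_*=\rho(x_*)$, and the assertions about settling. When $\beta\ge\beta_1$, settling is uniform in the initial configuration, so it also identifies the limit under $\pi_N$.

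Let $\beta<\beta_1$ and $\beta\neq\beta_2$. Take $c$ from Lemma 5.3, and choose $\delta$ in Lemma 7.1 so that $C\delta<c/4$. Run the stationary process for a rescaled time $e^{cN/2}$, divided into intervals of length $K_\delta$.

By Lemma 7.1 and the Markov property, with probability tending to one the system or its mirror image is held at the end of some interval in the first half of this period. By Lemma 5.3 it then remains held until the end of the period, again with probability tending to one.

As in the proof of Proposition 5.4, the densities at the end are then within any given $\varepsilon$ of $(\rho^*,\rho_*)$ or of $(\rho_*,\rho^*)$, with probability tending to one. The configuration at that time has law $\pi_N$. By symmetry the two alternatives have equal weight. $\square$
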